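\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\calC}{{\mathcal{C}}}
\newcommand{\calH}{{\mathcal{H}}}
\newcommand{\calU}{{\mathcal{U}}}
\newcommand{\fine}{{\mathcal{C}^\dagger}}
\newcommand{\NN}{{\mathbb{N}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\bdy}{{\partial}}
\newcommand{\from}{\colon}
\newcommand{\gp}[2]{(#1 \,|\, #2)}
\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ThmHilbert}{Theorem~\ref{Thm:Hilbert}}
\newtheorem*{ThmUniversal}{Theorem~\ref{Thm:Universal}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\begin{document}

\title{The boundary of the fine curve graph is Hilbert space}
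\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every closed orientable surface of positive genus, the Gromov
boundary of the fine curve graph is homeomorphic to $\ell^2$.  The graph
itself contains a quasi-isometric copy of every separable hyperbolic
geodesic space.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a closed, connected, orientable surface of genus at
least one.  A simple closed curve in $S$ is {\em essential} if it is not
null-homotopic.  The {\em fine curve graph} $\fine(S)$ has a vertex for
every essential simple closed curve; isotopic curves are not identified.
Disjoint curves are joined by an edge.  When $S$ is a torus, so are
curves meeting in a single point.  This graph was introduced by
J.\,Bowden, S.\,Hensel, and R.\,Webb~\cite{BHW}, who proved that it is
Gromov hyperbolic.  It plays the role for the homeomorphism group that
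the curve complex plays for the mapping class group; see also
\cite{BHMMW}.

Let $\ell^2$ be the separable infinite-dimensional Hilbert space.  Our
main result is:

\begin{ThmHilbert}
The Gromov boundary of $\fine(S)$ is homeomorphic to $\ell^2$.
\end{ThmHilbert}

In particular the boundary is contractible, locally contractible, and
homogeneous, and its topology does not depend on the genus.

The study of such boundaries goes back to P.\,Storm, who asked if the
boundary of the curve complex is connected.  S.\,Schleimer~\cite{Schleimer}
gave early evidence, by finding curve complexes with one end.
Connectivity was proved in most cases by C.\,Leininger and
Schleimer~\cite{LS09}, and in general by D.\,Gabai~\cite{Gabai09}.  It
was made quantitative by A.\,Wright~\cite{Wright}.  Attention then turned
to the homeomorphism type.  Hensel and P.\,Przytycki~\cite{HP}
conjectured that the boundary is always a N\"obeling space.  They proved
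this for the five-punctured sphere, and Gabai~\cite{Gabai14} did so for
all punctured spheres.  N\"obeling spaces are the finite-dimensional
analogues of $\ell^2$.

For the fine curve graph, the closest earlier result is due to Y.\,Long
and D.\,Tan~\cite{LongTan}.  They answered Storm's question in that
setting: in genus two or more the boundary is linearly connected, and it
is not compact.  Y.\,Jia and Long~\cite[Question~1.7]{JiaLong} then asked:

\begin{question}
\label{Que:JiaLong}
Is the Gromov boundary of the fine curve graph an $\ell^2$--manifold?
\end{question}

Theorem~\ref{Thm:Hilbert} answers this for closed orientable surfaces,
and identifies the manifold.  The same tools give a metric counterpart:

\begin{ThmUniversal}
Every separable, geodesic, Gromov hyperbolic space embeds
quasi-isometrically into $\fine(S)$.
\end{ThmUniversal}

So the fine curve graph of the torus contains every hyperbolic group,
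every curve complex, and real hyperbolic space of every dimension.  It
also contains every other fine curve graph $\fine(S')$ with $S'$ as
above, as these have countable $1$--dense subsets.

We make no progress here on the conjecture of Hensel and Przytycki
itself.  Nor do we treat surfaces with boundary, which Jia and Long
include in their question; see Remark~\ref{Rem:Boundary}.

The proof of Theorem~\ref{Thm:Hilbert} uses H.\,Toru\'nczyk's
characterization of $\ell^2$.  The main task is to show that the boundary
is an absolute retract.  Filling in spheres one dimension at a time is
not enough for this, because a constant is lost in each dimension.  We
need an estimate for unions of curves that does not depend on the number
of curves.  This is Proposition~\ref{Prop:Confine}.

\subsection*{Sources}

The surgery in Section~\ref{Sec:Defs} adapts the unicorn and bicorn
arguments of \cite{HPW, PS, Rasmussen}.  Sets of curves missing a fixed
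arc are used to study boundary points in \cite{BHW24}.  The covers in
Section~\ref{Sec:Spirals} are those of J.\,Dugundji~\cite{Dugundji}.  The
shears in Section~\ref{Sec:Universal} are a continuous version of a
construction of Leininger and Schleimer~\cite{LS14}.  K.\,Mann and
C.\,Rosendal~\cite{MannRosendal} have a related universality theorem for
homeomorphism groups.

\section{Definitions and basic results}
\label{Sec:Defs}

Fix a piecewise linear (PL) structure on $S$.  Unless we say otherwise,
arcs, finite graphs, annuli, and homeomorphisms are PL, and a {\em curve}
is an essential PL simple closed curve.  Let $\calC$ be the subgraph of
$\fine(S)$ spanned by these curves, and let $d$ be its path metric.  Two
curves in a common annulus are at distance at most two.

We call two vertices {\em near} if their distance is bounded by a
constant that does not depend on the curves under discussion.  We write
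$A \prec B$ if $A - B$ is bounded above by such a constant.  We write
$A \approx B$ if $A \prec B$ and $B \prec A$.

\begin{lemma}
\label{Lem:Surgery}
If $\alpha \cap \beta$ has at most $m$ components then $d(\alpha, \beta)$
is bounded in terms of $m$.  In particular $\calC$ is connected.
\end{lemma}

\begin{proof}
Replacing $\beta$ by a parallel copy, we may assume that the curves cross
transversely in $n \leq 2m$ points.  If $n \leq 1$ then
$d(\alpha, \beta) \leq 2$.  If $n \geq 2$, take an arc $e \subset \beta$
meeting $\alpha$ exactly in its endpoints.  The graph $\alpha \cup e$
contains two simple closed curves besides $\alpha$, and at least one is
essential.  After a small push it meets $\alpha$ at most once and $\beta$
at most $n - 1$ times.  Now induct on $n$.
\end{proof}

A subset of $S$ is {\em trivial} if every loop in it is null-homotopic in
$S$.  A graph is {\em $k$--trivial} if it becomes trivial when at most
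$k$ points, each interior to an edge, are removed.  A {\em bicorn} of
$\alpha$ and $\beta$ is a curve made of an arc of $\alpha$ and an arc of
$\beta$, meeting exactly in their endpoints.  Here $\alpha$ and $\beta$
may be curves or arcs.  Note that bicorns are essential by definition.

\begin{lemma}
\label{Lem:Trivial}
\leavevmode
\begin{enumerate}
\item
If the union of two arcs is not trivial, then they have a bicorn.
\item
Suppose that finitely many arcs share a point and that their pairwise
unions are trivial.  Then their union is trivial.
\item
Suppose that the curve $c$ is a union of $k$ arcs, each having trivial
union with an arc $e$.  Then $c \cup e$ is $k$--trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), call the arcs $e$ and $f$.  The fundamental group of $e \cup f$
is generated by loops made of a component of $f \setminus e$ and a subarc
of $e$.  One of these is essential.

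For (2), lift all the arcs to the universal cover of $S$, through a fixed
lift of the common point.  Any two lifts agree over the intersection of
the corresponding arcs.  So the whole union lifts.

For (3), arrange that the $k$ arcs have disjoint interiors, and
triangulate so that all arcs are subcomplexes.  Delete the first edge of
each of the $k$ arcs.  The remaining pieces are disjoint, and each lifts
compatibly with a fixed lift of $e$.  So their union with $e$ is trivial.
We recover $c \cup e$ by adding at most $k$ edges.
\end{proof}

Suppose that $N$ is a compact, connected, trivial subsurface.  Each
component of $\bdy N$ bounds a disk.  Since $\pi_1(S) \neq 1$, one of
these disks contains $N$.  We call it the {\em filling} of $N$.

\begin{lemma}
\label{Lem:Near}
Any two curves in a $k$--trivial graph are at distance bounded in terms
of $k$.
\end{lemma}

\begin{proof}
Let $G$ be the graph.  Remove small open intervals about the $k$ points,
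and take a thin regular neighborhood of what remains.  The fillings of
its components are nested or disjoint; let $D$ be their union.  The
closure of $G \setminus D$ consists of at most $k$ arcs.  If $G$ is not
trivial then neither is the union of these arcs with $\bdy D$.  So this
union contains a curve $\gamma$.  Every curve in $G$ meets $\gamma$ in at
most $2k$ components, and Lemma~\ref{Lem:Surgery} applies.
\end{proof}

\begin{lemma}
\label{Lem:PL}
The inclusion $\calC \to \fine(S)$ is a quasi-isometry.
\end{lemma}

\begin{proof}
Every topological simple closed curve has an annular neighborhood, and is
a uniform limit of PL curves disjoint from it~\cite{Epstein}.  So $\calC$
is $1$--dense.  It remains to show that if $\alpha$ and $\beta$ are
adjacent in $\fine(S)$, then sufficiently good PL approximations
$\alpha'$ and $\beta'$ are near in $\calC$.  This is clear when $\alpha$
and $\beta$ are disjoint.  If they meet in one point, choose subarcs of
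both which pass through this point and lie in the interior of a disk.
The corresponding subarcs of $\alpha'$ and $\beta'$ lie in the disk.  The
complementary arc of each approximation misses the other approximation.
Thus $\alpha' \cup \beta'$ is $2$--trivial, and Lemma~\ref{Lem:Near}
applies.
\end{proof}

We may therefore work in $\calC$.  The next two lemmas locate the
bicorns.

\begin{lemma}
\label{Lem:Slim}
Suppose that the curve $a$ is the union of arcs $e_1$ and $e_2$, and that
$c$ is any curve.  Then $a$ is near $c$, or is near a bicorn of $c$ and
$e_i$ for some $i$.
\end{lemma}

\begin{proof}
Triangulate so that $c$, $e_1$, and $e_2$ are subcomplexes.  Let $c_s$ be
the union of the first $s$ edges of $c$, starting from some vertex.  Take
$s$ maximal so that $c_s \neq c$ and both $c_s \cup e_1$ and
$c_s \cup e_2$ are trivial.  By Lemma~\ref{Lem:Trivial}(3) the graph
$c_{s+1} \cup a$ is $3$--trivial.  Either $c_{s+1} = c$, or $c_{s+1}$ has
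a bicorn with one of the $e_i$.  In both cases Lemma~\ref{Lem:Near}
finishes the proof.
\end{proof}

Now suppose that $\alpha$ and $\beta$ are oriented curves through a
common point $p$.  Triangulate so that both are subcomplexes and $p$ is a
vertex.  Let $\alpha_s$ and $\beta_t$ be the unions of their first $s$
and first $t$ edges, starting from $p$.  Say $\beta$ has $n$ edges.  For
$0 \leq t < n$ let $s(t)$ be least so that $\alpha_{s(t)} \cup \beta_t$
is not trivial.  If $\alpha_{s(t)} = \alpha$ set $\gamma_t = \alpha$.
Otherwise let $\gamma_t$ be a bicorn of $\alpha_{s(t)}$ and $\beta_t$.

\begin{lemma}
\label{Lem:Stairs}
We have $\gamma_0 = \alpha$.  Consecutive terms of
$\gamma_0, \ldots, \gamma_{n-1}, \beta$ are near.  Every bicorn of
$\alpha$ and $\beta$ occurs in some such sequence.
\end{lemma}

\begin{proof}
The first claim is immediate.  The function $s(t)$ is non-increasing.  So
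the $2$--trivial graph $\alpha_{s(t)} \cup \beta_{t+1}$ contains
$\gamma_t$ and the following term.  Finally, given a bicorn, take $p$ to
be one of its corners and orient so that it equals
$\alpha_s \cup \beta_t$.  Then $s(t) = s$, and the bicorn is $\gamma_t$.
\end{proof}

We use $[\alpha, \beta]$ for any geodesic in $\calC$ from $\alpha$ to
$\beta$.

\begin{proposition}
\label{Prop:Bicorn}
The graph $\calC$ is hyperbolic, and every bicorn of curves $\alpha$ and
$\beta$ is near a vertex of $[\alpha, \beta]$.
\end{proposition}

\begin{proof}
We use the criterion of Masur and Schleimer, in the form given by
Bowditch~\cite[Proposition~3.1]{Bowditch}.  Suppose that each pair $x, y$
of vertices of a connected graph lies in a chosen connected subgraph
$L(x,y)$.  Suppose that $L(x,y)$ has bounded diameter when
$d(x,y) \leq 1$, and always lies in a bounded neighborhood of
$L(x,z) \cup L(z,y)$.  Then the graph is hyperbolic and $L(x,y)$ is at
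bounded Hausdorff distance from every geodesic joining $x$ to $y$.

Take $L(\alpha, \beta)$ to be a neighborhood, of large fixed radius, of
the set consisting of $\alpha$, $\beta$, and their bicorns.  It is
connected by Lemma~\ref{Lem:Stairs}.  Adjacent curves have no bicorns.
The last hypothesis is Lemma~\ref{Lem:Slim}.
\end{proof}

Fix an oriented base curve $o$ and a point $p \in o$.  Write
$|\alpha| = d(o, \alpha)$, and write $\gp{\alpha}{\beta}$ for the Gromov
product based at $o$.  Let $X$ be the Gromov boundary of $\calC$.  The
product extends to $\calC \cup X$, where it satisfies
\[
\gp{\alpha}{\gamma} \succ \min \{ \gp{\alpha}{\beta}, \gp{\beta}{\gamma} \}.
\]
We use this freely, along with $|\alpha| \geq \gp{\alpha}{\beta}$ and the
following consequences of the triangle inequality:
\begin{align}
\label{Eq:Between}
\gp{\gamma}{\alpha} &\succ \gp{\alpha}{\beta}
  && \text{if $\gamma$ is near $[\alpha, \beta]$,} \\
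\label{Eq:Beyond}
\gp{\gamma}{\beta} &\succ |\gamma|
  && \text{if $\gamma$ is near $[o, \beta]$.}
\end{align}
Fix a visual metric on $X$: this is comparable to
$\exp(-\epsilon \gp{\xi}{\eta})$ for some fixed $\epsilon > 0$.  The
metric is complete~\cite[Section~6]{BonkSchramm}.

The curves lying in the one-skeleta of the iterated barycentric
subdivisions of a fixed triangulation form a countable $1$--dense subset
$o_1, o_2, \ldots$ of $\calC$.  For each $i$ and $n$ choose, if there is
one, a point $\xi \in X$ with $\gp{\xi}{o_i} \geq n$.  The chosen points
are dense, so $X$ is separable.

Finally, homeomorphisms act on $X$.  The next lemma is also proved, for
higher genus, in \cite{LongTan}.

\begin{lemma}
\label{Lem:Continuous}
If $h_k \to h$ uniformly and $\xi_k \to \xi$ in $X$, then
$h_k(\xi_k) \to h(\xi)$.
\end{lemma}

\begin{proof}
Choose $\alpha$ with $\gp{\alpha}{\xi}$ large.  For large $k$ the curves
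$h_k(o)$ and $h_k(\alpha)$ lie in annular neighborhoods of $h(o)$ and
$h(\alpha)$, so are within distance two of them.  Thus, as seen from
$h(o)$, both $h_k(\xi_k)$ and $h(\xi)$ have large product with
$h(\alpha)$.
\end{proof}

\section{No drift}
\label{Sec:Drift}

Suppose that a finite family of curves is close to a point of $X$.  A
curve in their union can switch between them many times, and
Proposition~\ref{Prop:Bicorn} allows it to drift by a constant at each
switch.  Our first tool shows that there is no drift if the curves are
first cut short, starting from a common point.

Let $\beta$ be a curve through $p$.  A {\em truncation} of $\beta$ at
{\em depth} $R$ is a pair of arcs $b \subset \beta$ and $J \subset o$,
both starting at $p$, with $J$ following the orientation of $o$, so that:
\begin{itemize}
\item
$b$ and $J$ have a bicorn $a$ with $\big| |a| - R \big| \leq C_0$, and
\item
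there is an interior point $q$ of $b$, not in $J$, so that
$(b \cup J) \setminus \{q\}$ is trivial.
\end{itemize}
Here $C_0$ bounds the size of the steps in Lemma~\ref{Lem:Stairs}.

Truncations exist whenever $0 \leq R < |\beta| - C_0$.  To see this,
apply Lemma~\ref{Lem:Stairs} to $\beta$ and $o$, in that order.  Some
$\gamma_t$ has $\big| |\gamma_t| - R \big| \leq C_0$, and this term is
not $\beta$.  Take $b = \beta_{s(t)}$ and $J = o_t$, the initial arcs
used to define $\gamma_t$.  Take $q$ to be the midpoint of the last edge
of $b$.

\begin{lemma}
\label{Lem:Short}
Let $(b, J)$ be a truncation of $\beta$ at depth $R$.  Suppose that the
curve $c$ is a union of at most four arcs, each having trivial union with
$J$.  Then $\gp{c}{\beta} \prec R$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{Lem:Trivial}(3) and~\ref{Lem:Near}, every bicorn of $c$
and $J$ is near $c$.  So Lemma~\ref{Lem:Slim} shows that $a$ is near $c$
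or near a bicorn of $c$ and $b$.  In either case $a$ is near
$[c, \beta]$.  Thus $\gp{c}{\beta} \prec |a| \approx R$ by
\eqref{Eq:Between}.
\end{proof}

\begin{proposition}
\label{Prop:Confine}
There is a constant $M$ with the following property.  Suppose that
$\beta_1, \ldots, \beta_m$ are curves through $p$, with truncations
$(b_i, J_i)$ at depths in $[R, R']$.  Suppose that
$\gp{\beta_i}{\beta_j} \geq R' + M$ for all $i$ and $j$.  Then
$\bigcup_i (b_i \cup J_i)$ has an open neighborhood $W$ so that
\[
\gp{c}{\beta_i} \succ R
\]
for every curve $c \subset W$ and every $i$.  Neither $M$ nor the
implied constant depends on $m$.
\end{proposition}

\begin{proof}
The arcs $J_i$ are nested.  Let $J_-$ be the shortest and $J_+$ the
longest.  We use the same subscripts for the associated $\beta$, $b$,
$a$, and $q$.

We first claim that $b_i \cup b_j$ is trivial for all $i$ and $j$.  If
not, then $b_i$ and $b_j$ have a bicorn $c$.  By
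Proposition~\ref{Prop:Bicorn} and \eqref{Eq:Between} we have
$\gp{c}{\beta_i} \succ R' + M$, and so $\gp{c}{\beta_-} \succ R' + M$.
On the other hand, $q_i$ cuts $b_i$ into two arcs.  Each has trivial
union with $J_i$, hence with $J_-$.  The same holds for $b_j$.  So
Lemma~\ref{Lem:Short} gives $\gp{c}{\beta_-} \prec R'$.  For large $M$
this is a contradiction, proving the claim.

By Lemma~\ref{Lem:Trivial}(2), the whole graph $\Delta = \bigcup_i b_i$
is trivial.  This is the step that removes the dependence on $m$.

Triangulate so that $o$, $q_+$, and all of the arcs are subcomplexes.
Let $N(\cdot)$ denote the regular neighborhood in the second barycentric
subdivision.  Let $Q$ be the disk $N(J_+)$, let $D$ be the filling of
$N(\Delta)$, and let $W$ be the interior of $N(\Delta) \cup Q$.

The set $D \cup Q$ contains $a_+$, so is not trivial.  As $D$ is a disk,
$\bdy D \cup Q$ is not trivial either.  So there is an arc
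$e \subset \bdy D$, meeting $Q$ exactly in its endpoints, and an arc
$f \subset Q$, so that $a' = e \cup f$ is a curve.  We note three things.
\begin{itemize}
\item
The arc $e$ misses $W$, because $\bdy D \subset \bdy N(\Delta)$.
\item
The arc $f$ lies in the interior of an annular neighborhood of $o$.  So
it extends to a curve $o'$ in that annulus, and $o'$ is near $o$.
\item
The curve $a'$ is near $a_+$.  Indeed, remove $q_+$ and a point of $e$
from the graph $b_+ \cup J_+ \cup a'$.  Every remaining loop is homotopic
into $(b_+ \setminus \{q_+\}) \cup Q$, and thence into
$(b_+ \cup J_+) \setminus \{q_+\}$.  So the graph is $2$--trivial.
\end{itemize}

Now let $c \subset W$ be a curve.  It misses $e$.  By
Lemma~\ref{Lem:Slim}, the curve $a'$ is near $c$ or near a bicorn of $c$
and $o'$.  So $a_+$ is near $[o, c]$.  It is also near $[o, \beta_+]$,
being a bicorn of these curves.  Two applications of \eqref{Eq:Beyond}
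give $\gp{c}{\beta_+} \succ |a_+| \succ R$.  Since
$\gp{\beta_+}{\beta_i} \geq R$, the result follows.
\end{proof}

\begin{remark}
\label{Rem:Boundary}
On a surface with boundary, peripheral curves are usually not vertices of
the graph.  But two peripheral loops can have a non-peripheral union.  So
the notion of triviality used above does not carry over directly.
\end{remark}

\section{Spirals}
\label{Sec:Spirals}

We now build continuous families of boundary points by twisting.  Let
$A = (\RR/\ZZ) \times [-1, 1]$ be an annulus in $S$ whose core $a$ is a
curve.  Let $I = \{0\} \times [-1, 1]$.  For $s \in \RR$ define $\tau^s$
to be the identity outside of $A$, and on $A$ set
\[
\tau^s(x, y) = (x + s(1 - |y|), y).
\]
This twists one half of $A$ and untwists the other.  It depends
continuously on $s$, and $\tau^0$ is the identity.

\begin{lemma}
\label{Lem:Spiral}
Let $\calH$ be a compact set of homeomorphisms.  For all sufficiently
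large $N$ the following holds.  If $h \in \calH$, and if the curve $c$
misses $\tau^N(I)$, then $h(a)$ is near $[o, h(c)]$.  The implied
constant does not depend on $A$, $\calH$, or $N$.
\end{lemma}

\begin{proof}
Set $o' = h^{-1}(o)$; we must show that $a$ is near $[o', c]$.  Let $A^+$
be the half of $A$ where $y \geq 0$.  If a curve contains no arc of $A^+$
joining the two boundary circles, then it misses some curve in $A^+$, and
so is near $a$.  Thus we may assume that both $o'$ and $c$ contain such
arcs.

Lift these arcs to $\RR \times [0, 1]$ and consider the horizontal
displacement between their endpoints.  The maps $h^{-1}$, for
$h \in \calH$, are equicontinuous.  So for the arc of $o'$ this
displacement is bounded in terms of $A$ and $\calH$.  The arc of $c$ lies
between consecutive lifts of $\tau^N(I)$, so its displacement has size at
least $N - 1$.  For large $N$, a lift of one arc therefore meets two
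lifts of the other.  So the union of the arcs is not trivial, and $o'$
and $c$ have a bicorn inside of $A$.  Now apply
Proposition~\ref{Prop:Bicorn}.
\end{proof}

Fix an open disk $O$ about $p$, whose closure is a disk.  We need one
boundary point that stays out of $O$.

\begin{lemma}
\label{Lem:Seed}
There are curves $\gamma_k$, missing $O$, which converge to a point
$\xi_0 \in X$.
\end{lemma}

\begin{proof}
Choose a homeomorphism $F$ which is the identity on $O$ and whose mapping
class is pseudo-Anosov (Anosov, for the torus).  Passing to isotopy
classes gives a $1$--Lipschitz map from $\calC$ to the curve complex (the
Farey graph, for the torus).  There $F$ is loxodromic~\cite{MM}.  So $F$
is loxodromic on $\calC$.  Take $\gamma_k = F^k(\gamma_0)$, where
$\gamma_0$ misses $O$.
\end{proof}

\begin{proposition}
\label{Prop:AR}
The boundary $X$ is an absolute retract.
\end{proposition}

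\begin{proof}
Since $X$ is complete and separable, it is isometric to a closed subset
of a separable Banach space $E$.  By Dugundji's theorem~\cite{Dugundji}
it suffices to find a retraction $E \to X$.  Write $u(z)$ for the
distance from $z \in E$ to $X$.

{\em The cover.}  Cover $E \setminus X$ by the balls $B(z, u(z)/4)$.  In
a separable metric space, every open cover has a countable open
refinement in which each member meets only finitely many
others~\cite[Section~5.3]{Engelking}.  Let $\{U_v\}_{v \in \NN}$ be such
a refinement.  Call distinct indices $v$ and $w$ {\em neighbors} if $U_v$
meets $U_w$.  Choose continuous functions
$t_v \from E \setminus X \to [0,1]$, supported in $U_v$, with
$\max_v t_v = 1$ everywhere.

Say $U_v \subset B(z_v, u(z_v)/4)$.  Choose $x_v \in X$ within $2u(z_v)$
of $z_v$, and define $n_v$ by $u(z_v) = \exp(-\epsilon n_v)$.  If
$z \in U_v$ then $u(z)/u(z_v)$ lies in $[3/4, 5/4]$ and
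$\|z - x_v\| \leq 3u(z)$.  So for neighbors we have $n_v \approx n_w$ and
$\gp{x_v}{x_w} \succ n_v$.

{\em The annuli.}  Every curve is equal or adjacent to a curve through
$p$: push a finger from a parallel copy.  So we may choose curves
$\beta_v$ through $p$ with $\gp{\beta_v}{x_v} \geq n_v$.  Call $v$
{\em deep} if $n_v$ exceeds a large fixed constant.  For deep $v$, choose
a truncation $(b_v, J_v)$ of $\beta_v$ at depth $n_v/2$.

Let $\sigma$ be a set of deep indices whose sets $U_v$ have a common
point.  For $v, w \in \sigma$ we have
$\gp{\beta_v}{\beta_w} \succ n_v \approx n_w$.  So
Proposition~\ref{Prop:Confine} applies to these truncations.  It gives an
open set $W_\sigma$ so that
\begin{equation}
\label{Eq:Confined}
\gp{c}{x_v} \succ n_v/2
\quad \text{for all curves $c \subset W_\sigma$ and all $v \in \sigma$.}
\end{equation}
A deep index $v$ belongs to only finitely many sets $\sigma$.  Let $W_v$
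be a connected open neighborhood of $b_v \cup J_v$ contained in all of
the corresponding $W_\sigma$.  If $v$ is not deep, set $W_v = S$.

Each $W_v$ is connected, contains $p$, and contains a curve.  So we may
choose curves $a_v \subset W_v$ which meet $O$ and are pairwise
transverse.  Choose a closed disk $O_v \subset O$, about a point of
$a_v$, missing $a_w$ for all neighbors $w$.  Next choose an annulus
$A_v \subset W_v$ with core $a_v$, so thin that it misses $O_w$ for all
neighbors $w$.  Parametrize it so that its transverse arc $I_v$ lies in
$O_v$.  Let $\tau_v^s$ be the associated homeomorphisms.

{\em The retraction.}  We choose numbers $N_v > 0$ inductively.  Given
$N_w$ for $w < v$, apply Lemma~\ref{Lem:Spiral} to $A_v$ and the compact
set
\[
\calH_v = \{ \tau_1^{s_1} \circ \cdots \circ \tau_{v-1}^{s_{v-1}}
  \mid 0 \leq s_w \leq N_w \}
\]
to obtain $N_v$.  For $z \in E \setminus X$ define
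\[
g_z = \tau_1^{N_1 t_1(z)} \circ \tau_2^{N_2 t_2(z)} \circ \cdots
\qquad \text{and} \qquad r(z) = g_z(\xi_0).
\]
Locally, only finitely many factors differ from the identity.  So $r$ is
continuous on $E \setminus X$, by Lemma~\ref{Lem:Continuous}.  Extend $r$
by the identity on $X$.  It remains to check continuity at the points of
$X$.

Take $z \notin X$ with $u(z)$ so small that every index in
$\sigma = \{ w \mid z \in U_w \}$ is deep.  Choose $v$ with $t_v(z) = 1$.
Split the composition at $v$, writing
\[
g_z = h \circ \tau_v^{N_v} \circ h', \qquad h \in \calH_v.
\]
Both $h$ and $h'$ are products of homeomorphisms supported in annuli
$A_w$ with $w \in \sigma \setminus \{v\}$.  This has two consequences.

First, $h'$ fixes $I_v$.  The curves $\gamma_k$ of Lemma~\ref{Lem:Seed}
miss $I_v$, so the curves $\tau_v^{N_v} h'(\gamma_k)$ miss
$\tau_v^{N_v}(I_v)$.  By Lemma~\ref{Lem:Spiral}, the curve $h(a_v)$ is
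near $[o, g_z(\gamma_k)]$ for all $k$.  Thus
$\gp{r(z)}{h(a_v)} \succ |h(a_v)|$, by \eqref{Eq:Beyond}.

Second, $h(a_v)$ lies in $\bigcup_{w \in \sigma} A_w \subset W_\sigma$.
So \eqref{Eq:Confined} gives $\gp{h(a_v)}{x_v} \succ n_v/2$, and in
particular $|h(a_v)| \succ n_v/2$.

Together these give $\gp{r(z)}{x_v} \succ n_v/2$.  Hence
$\|r(z) - z\|$ is at most a constant multiple of $\sqrt{u(z)}$.  So $r$
is continuous at every point of $X$.
\end{proof}

\section{Fingers}
\label{Sec:Fingers}

Our last tool moves a compact subset of $X$ away from a given finite set
of curves, at a prescribed depth.  The motion pushes out a long thin
finger, parallel to $o$.

Let $A = (\RR/\ZZ) \times [0, 1]$ be an annulus whose core is a curve.  A
{\em tie} is an arc $\{x\} \times [0, 1]$.  A {\em box} is a disk
$[x, x'] \times [0, 1]$, and its {\em ends} are its two bounding ties.

\begin{lemma}
\label{Lem:Box}
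Let $Q$ be a box, and let $Q^+ \supset Q$ be a box or all of $A$.
Suppose that the curve $\gamma$ meets $A$ in ties, and that at most two
of these lie in $Q^+$ without crossing the interior of $Q$.  Suppose that
the curve $c$ misses an arc $f \subset Q$ joining the ends of $Q$.  Then
some curve missing the interior of $Q^+$ is near $[c, \gamma]$.
\end{lemma}

\begin{proof}
Shrink $Q$ slightly, so that its ends are not ties of $\gamma$.  We first
find a curve $a$, near $[c, \gamma]$, which has at most three arcs
outside of $Q^+$.  If at most one tie of $\gamma$ lies in $Q$, take
$a = \gamma$.

Otherwise, since $\gamma$ is essential, some arc $e$ of
$\gamma \setminus Q$ closes up through $Q$ to give an essential loop.
Prolong $e$ along the ties at its endpoints until it first meets $f$.
Joining the new endpoints along $f$ gives a bicorn $a$ of $\gamma$ and
$f$.  As $c$ misses $f$, Lemma~\ref{Lem:Slim} shows that $a$ is near $c$
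or near a bicorn of $c$ and $\gamma$.  So $a$ is near $[c, \gamma]$, as
required.

If $Q^+$ is a box then $a \cup \bdy Q^+$ is $3$--trivial, and contains a
curve missing the interior of $Q^+$.  If $Q^+ = A$ then a parallel curve
just outside of $A$ meets $a$ at most six times.  Apply
Lemma~\ref{Lem:Near} or Lemma~\ref{Lem:Surgery}, respectively.
\end{proof}

\begin{proposition}
\label{Prop:Finger}
Suppose that $K \subset X$ is compact, that $R \from K \to [0, \infty)$
is continuous, and that $\Gamma$ is a finite set of curves.  Then there
is a continuous map $g \from K \to X$ so that
\[
\gp{g(\xi)}{\xi} \succ R(\xi)
\qquad \text{and} \qquad
\gp{g(\xi)}{\gamma} \prec R(\xi)
\]
for all $\xi \in K$ and $\gamma \in \Gamma$.  The implied constants do
not depend on $K$, $R$, or $\Gamma$.
\end{proposition}

\begin{proof}
Let $M'$ be a large constant.  Using compactness, enlarge $\Gamma$ so
that each $\xi \in K$ has a curve $\gamma_\xi \in \Gamma$ with
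\begin{equation}
\label{Eq:Approx}
\gp{\xi}{\gamma_\xi} \geq \max R + M'.
\end{equation}
Choose a thin annulus $A$, parallel to and disjoint from $o$, which the
curves of $\Gamma$ meet in ties.  Choose the coordinates, and
$\eta \in (0, 1/10)$, so that distinct ties of these curves are more than
$4\eta$ apart and none lies over $[-2\eta, 2\eta]$.  For
$0 \leq t \leq 1 - 5\eta$ define boxes
\[
Q_t = [-\eta, t + \eta] \times [0,1],
\qquad
Q_t^+ = [-2\eta, t + 2\eta] \times [0,1].
\]
For $\xi \in \calC \cup X$ let $\rho_t(\xi)$ be the supremum of
$\gp{\xi}{\alpha}$ over all curves $\alpha$ missing the interior of
$Q_t^+$.  This is non-increasing in $t$.  By hyperbolicity,
\begin{equation}
\label{Eq:Rho}
\rho_t(\xi) \succ \min \{ \rho_t(\xi'), \gp{\xi}{\xi'} \}.
\end{equation}

{\em The length of the finger.}  Fix $\gamma \in \Gamma$.  We have
$\rho_0(\gamma) = |\gamma|$, since $\gamma$ misses $Q_0^+$.  Any curve
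missing the interior of $Q_t^+$ misses the horizontal midline of $Q_t$.
So Lemma~\ref{Lem:Box} and \eqref{Eq:Between} give
$\rho_t(\gamma) \prec \rho_{t'}(\gamma)$ whenever
$t \leq t' \leq t + \eta$.  Taking $Q^+ = A$ instead, they show that
$\rho_{1 - 5\eta}(\gamma)$ is bounded.  Thus $\rho_t(\gamma)$ descends
from $|\gamma|$ to a bounded value, in bounded steps.

So for each $\xi \in K$ there is some $t$ with
$\rho_t(\gamma_\xi) \approx R(\xi)$.  If $M'$ is large then
\eqref{Eq:Approx} and \eqref{Eq:Rho} give
$\rho_t(\xi') \approx R(\xi')$ for all $\xi'$ in a neighborhood of $\xi$.
Average these local choices of $t$ with a partition of unity.  As
$\rho_t$ is monotone in $t$, we obtain a continuous function $t(\xi)$
with
\[
\rho_{t(\xi)}(\xi) \approx R(\xi).
\]

{\em The finger.}  The set $Q_t^+ \setminus Q_t$ consists of a left and a
right margin.  Choose a homeomorphism $k_0$, supported in $Q_0^+$, which
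sends the segment $Q_0 \cap \{ y = 1/3 \}$ into the left margin and the
segment $Q_0 \cap \{ y = 2/3 \}$ into the right margin.  Stretch $Q_0$
onto $Q_t$ and carry the margins along.  Conjugating $k_0$ by this map
gives homeomorphisms $k_t$, supported in $Q_t^+$, with the same property
and depending continuously on $t$.  Define $g(\xi) = k_{t(\xi)}(\xi)$.
This is continuous by Lemma~\ref{Lem:Continuous}.

Fix $\xi \in K$ and write $t = t(\xi)$.  The map $k_t$ fixes $o$, and
every curve $\alpha$ missing the interior of $Q_t^+$.  So it preserves
products with such $\alpha$, and preserves $\rho_t$.  Choosing $\alpha$
to nearly realize $\rho_t(\xi)$ gives $\gp{g(\xi)}{\xi} \succ R(\xi)$.

For the other inequality, let $c$ be any curve sufficiently close to
$\xi$.  By \eqref{Eq:Rho} we have $\rho_t(c) \approx R(\xi)$.  Suppose
that $c$ missed some arc of $Q_t$ joining its ends.  Then
Lemma~\ref{Lem:Box} and \eqref{Eq:Between} would give
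$\gp{c}{\gamma_\xi} \prec \rho_t(c)$.  For large $M'$ this contradicts
\eqref{Eq:Approx}.  It follows that $c$ contains an arc in $Q_t$ running
from bottom to top.

This arc meets both of the segments moved by $k_t$.  So $k_t(c)$ contains
an arc $f \subset Q_t$ joining the ends of $Q_t$.  A parallel copy of
$k_t(c)$ misses $f$.  Applying Lemma~\ref{Lem:Box} and \eqref{Eq:Between}
once more, we find that for every $\gamma \in \Gamma$
\[
\gp{k_t(c)}{\gamma} \prec \rho_t(k_t(c)) = \rho_t(c) \prec R(\xi).
\]
Now let $c$ tend to $\xi$.
\end{proof}

\section{Proving the main theorem}

Let $\calU$ be an open cover of a space $Y$.  Two maps into $Y$ are
{\em $\calU$--close} if, at each point, their values lie in a common
member of $\calU$.  A sequence of subsets of $Y$ is {\em discrete} if
every point has a neighborhood meeting at most one of them.  We recall
the theorem of Toru\'nczyk~\cite{Torunczyk}; see also \cite{BBMW}.

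\begin{theorem}
\label{Thm:Torunczyk}
Let $Y$ be a separable, completely metrizable absolute retract.  Suppose
that for every open cover $\calU$, and all maps
$f_n \from [0,1]^n \to Y$, there are maps $g_n$ which are $\calU$--close
to $f_n$ and whose images form a discrete sequence.  Then $Y$ is
homeomorphic to $\ell^2$. \qed
\end{theorem}

All of the pieces are now in place.

\begin{theorem}
\label{Thm:Hilbert}
The Gromov boundary of $\fine(S)$ is homeomorphic to $\ell^2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{Lem:PL} this boundary is homeomorphic to $X$.  We saw in
Section~\ref{Sec:Defs} that $X$ is complete and separable.  It is an
absolute retract by Proposition~\ref{Prop:AR}.  So suppose that $\calU$
and $f_n$ are given, as in Theorem~\ref{Thm:Torunczyk}.

Choose a $1$--Lipschitz function $\omega \from X \to (0, 1]$ so that each
ball $B(\xi, \omega(\xi))$ lies in a member of $\calU$.  Set
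$R(\xi) = R_0 - \epsilon^{-1} \log \omega(\xi)$.  Take the constant $R_0$
so large that the first inequality of Proposition~\ref{Prop:Finger}
places $g(\xi)$ within $\omega(\xi)/2$ of $\xi$.

We define $g_n$ inductively.  Let $K_n$ be the image of $f_n$.  Choose a
finite set of curves $\Gamma_n$ containing $o_1, \ldots, o_n$.  We also
require that every point in the images of $g_1, \ldots, g_{n-1}$ has
product with some curve of $\Gamma_n$ much larger than the maximum of $R$
on $K_n$.  This is possible by compactness.  Apply
Proposition~\ref{Prop:Finger} to $K_n$, $R$, and $\Gamma_n$ to obtain
$g$, and set $g_n = g \circ f_n$.  Then $g_n$ is $\calU$--close to $f_n$,
and its image is disjoint from the earlier images.

The images are compact and pairwise disjoint.  So if they are not
discrete, there are points $\zeta_j = g_{n_j}(y_j)$, with
$n_j \to \infty$, converging to some $\zeta \in X$.  Set
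$\xi_j = f_{n_j}(y_j)$.  Since $\omega$ is $1$--Lipschitz we have
$\omega(\zeta_j) \leq \frac{3}{2} \omega(\xi_j)$.  So the numbers
$R(\xi_j)$ are at most some $R^*$.  Fix $i$.  Once $n_j \geq i$, the
second inequality of Proposition~\ref{Prop:Finger} gives
$\gp{\zeta_j}{o_i} \prec R^*$.  Thus $\gp{\zeta}{o_i} \prec R^*$ for all
$i$.  This is impossible, as the curves $o_i$ are $1$--dense.  So
Theorem~\ref{Thm:Torunczyk} applies.
\end{proof}

\section{Universality}
\label{Sec:Universal}

We end by embedding a cone on a ball in a function space into $\calC$.

Fix a pseudo-Anosov map $F$ of $S$ (linear Anosov, for the torus) and its
singular flat metric.  Say that $F$ stretches vertically, and contracts
horizontally, by $\lambda > 1$.  We use the PL structure of this metric.
The vertical foliation is minimal and has no saddle connections.  So for
each $w > 0$ there is a length $L(w)$ such that every vertical segment of
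length $L(w)$ crosses every horizontal segment of length $w$.  Here
segments are required to miss the singularities.

Rescale so that $S$ contains a nonsingular embedded rectangle
$[-10, 10] \times [0, 1]$.  Choose a curve $\alpha_0$ which misses the
singularities and has a vertical edge.  Replace it by its image under a
large negative power of $F$.  Then $\alpha_0$ has an annular neighborhood
containing all horizontal segments of length four that start on
$\alpha_0$.  Set $\alpha_k = F^k(\alpha_0)$.  As in Lemma~\ref{Lem:Seed},
the map $F$ is loxodromic.  So there is $\kappa > 0$ with
$d(\alpha_j, \alpha_k) \approx \kappa |j - k|$.

Let $\mathcal{B}$ be the set of PL functions
$\phi \from [0,1] \to [-1, 1]$ vanishing at both endpoints, with the
supremum norm.  For $\phi \in \mathcal{B}$ define a homeomorphism
$s_\phi$, supported in the rectangle, by $s_\phi(x, y) = (x + \mu, y)$.
Here $\mu$ is the number closest to $\phi(y)$ subject to
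$|\mu| \leq (10 - |x|)/2$.  Note that $\mu = \phi(y)$ when $|x| \leq 8$.

\begin{lemma}
\label{Lem:Cone}
Suppose that $\phi, \psi \in \mathcal{B}$.  Let
$m \in \{0, 1, \ldots, \infty\}$ be maximal so that
$\|\phi - \psi\| \leq 2\lambda^{-m}$.  Then for all $j, k \geq 0$
\[
d(s_\psi(\alpha_j), s_\phi(\alpha_k)) \approx
  \kappa \, (j + k - 2 \min \{ j, k, m \}).
\]
\end{lemma}

\begin{proof}
Set $\theta = \phi - \psi$ and $s = s_\psi^{-1} \circ s_\phi$.  We must
estimate $d(\alpha_j, s(\alpha_k))$.  The map $s_\psi^{-1}$ is
$2$--Lipschitz on horizontal lines.  So $s$ moves each point
horizontally, by at most $4\lambda^{-m}$.  By the choice of $\alpha_0$,
it follows that $s(\alpha_i)$ is near $\alpha_i$ for all $i \leq m$.
This proves the lemma when $\min \{ j, k \} \leq m + C_1$, for any fixed
constant $C_1$.

Suppose instead that $j$ and $k$ exceed $m + C_1$, with $C_1$ large.  It
is enough to show that $\alpha_m$ is near $[\alpha_j, s(\alpha_k)]$, for
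then
\[
d(\alpha_j, s(\alpha_k)) \approx
  d(\alpha_j, \alpha_m) + d(s(\alpha_m), s(\alpha_k)) \approx
  \kappa (j + k - 2m).
\]

The curve $\alpha_k$ has a long vertical edge.  So it contains a segment
$\{x_0\} \times [0,1]$ with $|x_0| \leq 1$.  The map $s$ sends this to
the graph $x = x_0 + \theta(y)$.  Since $\theta(0) = 0$, a subarc of the
graph lies in a rectangle of width $\|\theta\|$ and height one, and joins
its vertical sides.  Now apply $F^{-m}$.  The curve
$c = F^{-m} s(\alpha_k)$ contains an arc $f$ joining the vertical sides
of an embedded rectangle $Q$.  The width of $Q$ lies in $(2/\lambda, 2]$
and its height is at most one.

For large $C_1$ the vertical edge of $\alpha_{j-m}$ crosses $Q$ at least
twice.  Narrow $Q$ slightly so that its vertical sides miss this edge.
Let $e$ be the segment between two consecutive crossings; it has bounded
length.  Prolong $e$ into $Q$ at both ends, and close it up in two ways:
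along $f$, giving $a$, and along the horizontal midline of $Q$, giving
$a_0$.

The loop $a_0$ consists of one vertical and one horizontal segment, so it
is essential by the Gauss--Bonnet theorem.  Both segments have bounded
length, so $a_0$ meets $\alpha_0$ in a bounded number of components.
Thus $a_0$ is near $\alpha_0$.  The loop $a$ is homotopic to $a_0$, and
$a \cup a_0$ is $1$--trivial.  So $a$ is a bicorn of $\alpha_{j-m}$ and
$c$ which is near $\alpha_0$.  By Proposition~\ref{Prop:Bicorn}, the
curve $\alpha_0$ is near $[\alpha_{j-m}, c]$.  Applying $F^m$ completes
the proof.
\end{proof}

\begin{theorem}
\label{Thm:Universal}
Every separable, geodesic, Gromov hyperbolic space embeds
quasi-isometrically into $\fine(S)$.
\end{theorem}

\begin{proof}
Let $Z$ be such a space.  Attach a ray at each point of a countable
$1$--dense subset.  The result is still separable and hyperbolic, and
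every point is within distance one of a geodesic ray from the basepoint.
So we may assume that $Z$ is visual.  Its boundary is separable, by the
argument used for $X$.  Give $\bdy Z$ a visual metric $d_\infty$ of
diameter at most one.

By the theorem of Bonk and Schramm~\cite[Theorem~8.2]{BonkSchramm}, the
space $Z$ is quasi-isometric to the hyperbolic cone on $\bdy Z$.  Up to
quasi-isometry, this cone is the set of pairs $(z, j)$, with
$z \in \bdy Z$ and $j \geq 0$ an integer, where the distance from
$(z, j)$ to $(z', k)$ is
\[
j + k - 2 \min \{ j, k, -\log_\lambda d_\infty(z, z') \}.
\]

By the Banach--Mazur theorem, $\bdy Z$ embeds isometrically in the unit
ball of $C[0,1]$.  After reparametrizing and extending the functions
linearly, we may assume that they vanish at both endpoints.  Write the
embedding as $z \mapsto \phi_z$.  For each pair $(z, j)$ choose
$\phi \in \mathcal{B}$ within $\lambda^{-j}$ of $\phi_z$, and send
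$(z, j)$ to $s_\phi(\alpha_j)$.  The approximation changes the minimum
above by a bounded amount.  So Lemma~\ref{Lem:Cone} shows that this is a
quasi-isometric embedding into $\calC$.  Lemma~\ref{Lem:PL} finishes the
proof.
\end{proof}

\end{document}
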